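\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{On Global Deformations of Fano Threefolds of Picard Number One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{que}[thm]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Hom}{Hom}
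\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\begin{abstract}
We prove that if one fibre of a connected smooth family of compact complex manifolds is a Fano threefold of Picard number $1$, then so is every fibre. No K\"ahler assumption is made. This extends T.~Dorsch's theorem on quartic double solids to all seventeen families. We also prove that a Moishezon threefold with $p_g=0$ which is homeomorphic to a Fano threefold of Picard number $1$ is Fano. This follows from a sharp bound for the third Betti number.
\end{abstract}
\maketitle

\section{Introduction}

This paper determines the global deformations of all Fano threefolds of Picard number $1$.

\begin{thm}\label{main}
Let $\pi\colon\fX\to B$ be a smooth family of compact complex manifolds over a connected complex manifold. If one fibre of $\pi$ is a Fano threefold of Picard number $1$, then every fibre is a Fano threefold of Picard number $1$, of the same index and degree.
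\end{thm}

We call any fibre of such a family a \emph{global deformation} of Fano threefolds of Picard number $1$. For quartic double solids the statement is the main theorem of Dorsch \cite{Dor}, who discusses two general problems.

\begin{que}\label{q1}
Must a smooth limit of Fano manifolds of Picard number $1$ be Fano?
\end{que}

\begin{que}\label{q2}
Must a Moishezon threefold with the topological type of a Fano threefold of Picard number $1$ be Fano?
\end{que}

Theorem~\ref{main} answers Question~\ref{q1} completely in dimension $3$. On Question~\ref{q2} we prove the following.

\begin{thm}\label{homeo}
Let $X$ be a Moishezon threefold with $H^0(X,K_X)=0$ which is homeomorphic to a Fano threefold $V$ of Picard number $1$. Then $X$ is Fano, of the same index and degree as $V$.
\end{thm}

The condition $H^0(X,K_X)=0$ is automatic if $b_3(V)=0$, for instance for the Fano threefolds of genus $12$. We do not decide whether it is always automatic. That would require excluding, among others, projective Calabi--Yau threefolds and threefolds of general type with the given topology.

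Theorem~\ref{homeo} comes from a numerical characterization of Fano threefolds.

\begin{thm}\label{betti}
Let $X$ be a Moishezon threefold with
\[
\Pic X=\Z L,\qquad L\text{ big},\qquad -K_X=rL,\qquad r\geq1,\qquad d=L^3>0 .
\]
Then $X$ has unobstructed deformations, and almost every small deformation of $X$ is a small resolution of a Fano threefold with at most terminal Gorenstein singularities. There is a smooth Fano threefold $V$ of Picard number $1$, index $r$ and degree $d$, and
\[
b_3(X)\leq b_3(V),
\]
with equality if and only if $X$ is Fano.
\end{thm}

Fano threefolds of Picard number $1$ form seventeen families, which are distinguished by index and degree \cite{IP}. For $\PP^3$ and the quadric, Theorem~\ref{main} follows from work of Koll\'ar \cite{Kol91} and Nakamura \cite{Nak87}; see Siu \cite{Siu} and Hwang \cite{Hwa} for these manifolds in every dimension. In index $2$, degree $5$ was treated by Koll\'ar \cite{Kol91}, degree $3$ by Nakamura \cite{Nak96}, and degrees $4$ and $2$ by Dorsch \cite{Dor}. To our knowledge the other eleven cases are new: degree $1$ in index $2$, and all ten families of index $1$. Koll\'ar and Nakamura also study Question~\ref{q2}, and bounds for $b_3$ are central to \cite{Nak96} and \cite{Dor}. For limits of manifolds with ample canonical bundle we refer to recent work of Li \cite{Li}.

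Here is an outline of the proof of Theorem~\ref{main}. The limit $X$ has $\Pic X=\Z L$ with $L$ big. As in \cite{Dor}, it contains no curve of degree $0$, because such a curve would deform to the Fano fibres. The task is to exclude curves $C$ with $L\cdot C<0$, which we call \emph{negative}.

The earlier proofs in index $2$ analyse the map given by $|L|$ on $X$ itself. We first deform the pair $(X,C)$. The tool is a vanishing theorem
\[
H^2(X,T_X\otimes\cI_Z)=0
\]
for suitable subspaces $Z$ supported on negative curves (Proposition~\ref{vanishing}). It is proved by studying the sections of an extension, in the spirit of Reider's method \cite{Rei}. It allows us to keep $C$, remove all other negative curves, and make the normal bundle of $C$ balanced.

Next we choose $K_X\cdot C$ minimal among all global deformations. Then $C$ cannot be smoothed together with a rational curve of small degree meeting it. With one exception, this forces the blow-up of $X$ along $C$ to be projective, and its extremal contraction gives a contradiction. Mori theory on such blow-ups was used before by Bonavero and Takayama \cite{BT}. The exception concerns sextic double solids and is removed by counting moduli.

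\section{Notation and auxiliary results}

Unless singularities are mentioned, a threefold is a connected compact complex manifold of dimension $3$. A smooth family is a proper holomorphic submersion $\fX\to B$ with connected fibres $\fX_t$. Line bundles are written additively, and nef means of non-negative degree on every curve. The degree of a Fano threefold of Picard number $1$ is the cube of the ample generator of its Picard group. We use freely that Moishezon manifolds have projective modifications and satisfy Hodge decomposition and Hodge symmetry.

The first part of the next lemma is well known (cf.\ \cite[Section~3]{Dor}). The case $p=0$ of the second part is due to Koll\'ar \cite[5.3.8]{Kol91}.

\begin{lem}\label{AN}
Let $X$ be a threefold with $\Pic X=\Z L$ and $L$ big.
\begin{enumerate}
\item Only finitely many integral curves $C\subset X$ satisfy $L\cdot C\leq0$.
\item $H^1(X,\Omega^p_X(-jL))=0$ for $p\in\{0,1\}$ and $j\geq1$.
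\end{enumerate}
\end{lem}

\begin{proof}
Choose a modification $g\colon X'\to X$ with $X'$ smooth and projective, whose exceptional locus $\Sigma$ is a simple normal crossing divisor. Let $A$ be a general very ample divisor on $X'$. Then $g^*g_*A=A+F$ with $F\geq0$ exceptional, and $g_*A\sim mL$ with $m>0$. Hence $L$ is positive on every integral curve not contained in $g(\Sigma)$. This proves (1).

The $\Q$-divisor $A_j=jg^*L-\frac jmF$ is ample and its fractional part is supported on $\Sigma$. For such a divisor the logarithmic Akizuki--Nakano theorem gives
\[
H^q\bigl(X',\Omega^p_{X'}(\log\Sigma)(-\lceil A_j\rceil)\bigr)=0\qquad\text{for }p+q<3.
\]
This is the Serre dual of \cite[Theorem~2.1.1]{AMPW}; see also \cite[6.2]{EV}. The sheaf in question is locally free, contains $g^*(\Omega^p_X(-jL))$, and agrees with it outside $\Sigma$. By Hartogs' theorem its direct image is $\Omega_X^p(-jL)$. The first cohomology of a direct image injects into the first cohomology of the sheaf, so (2) follows.
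\end{proof}

We need the base point free theorem on Moishezon manifolds.

\begin{lem}\label{bpf}
Let $Y$ be a Moishezon manifold, $E\subset Y$ a smooth, possibly empty divisor, and $c\in[0,1)$ rational. Let $N$ be a nef and big line bundle which is a positive rational multiple of $-(K_Y+cE)$. Then $mN$ is globally generated for all $m\gg0$. If $N$ is positive on every curve, it is ample.
\end{lem}

\begin{proof}
Take a log resolution $g\colon Y'\to Y$ with $Y'$ projective, and write $K_{Y'}+\Theta=g^*(K_Y+cE)$. Then $g^*N-(K_{Y'}+\Theta)$ is nef and big. The divisor $\lceil-\Theta\rceil$ is effective and exceptional, so $jg^*N+\lceil-\Theta\rceil$ and $jg^*N$ have the same sections for all $j$. Under these conditions $mg^*N$ is globally generated for all $m\gg0$ by \cite[Theorem~2.1]{Fjn}, hence so is $mN$. If $N$ is positive on curves, the induced morphism is finite.
\end{proof}

The following lemma extends an argument of \cite[Section~3]{Dor} to arbitrary curves.

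\begin{lem}\label{zero}
Let $\fX\to B$ be a smooth family over a ball, possibly of dimension $0$, such that $X=\fX_0$ is as in Lemma~\ref{AN}. Let $C\subset X$ be an integral curve with $L\cdot C\leq0$. Then $K_X\cdot C\geq0$. If $K_X\cdot C=0$, every nearby fibre contains a curve of canonical degree $0$.
\end{lem}

\begin{proof}
Let $u\colon\tilde C\to X$ be the normalization of $C$. Let $R$ be the germ parametrizing the deformations of $(\tilde C,u)$ as a map to the fibres of $\fX\to B$, up to isomorphism. The standard estimate (cf.\ \cite[II.1.7, II.1.17]{Kol96}) reads
\[
\dim R\geq\dim B+\chi(u^*T_X)-\chi(T_{\tilde C})=\dim B-K_X\cdot C .
\]
By Lemma~\ref{AN}(1), the fibre of $R\to B$ over $0$ is a point. So this map is finite and $\dim R\leq\dim B$. If equality holds, its image is a neighbourhood of $0$.
\end{proof}

\section{Results on Moishezon threefolds and their deformations}

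In this section we reduce the three theorems to two main lemmas. We work with the following class of threefolds.

\begin{assum}\label{A}
The threefold $X$ satisfies $\Pic X=\Z L$ with $L$ big, $-K_X=rL$ with $r\geq1$, and $d=L^3>0$.
\end{assum}

A \emph{negative curve} is an integral curve $C\subset X$ with $L\cdot C<0$. If $r\geq3$, then $X$ is $\PP^3$ or a quadric, by the theorem of Koll\'ar and Nakamura (\cite[Section~5.3]{Kol91}; it is stated in this form in \cite[Proposition~2.1]{BP}). So negative curves can only exist if $r\leq2$.

\begin{lem}\label{basic}
Under Assumption~\ref{A} the following statements hold.
\begin{enumerate}
\item $H^q(X,\cO_X)=H^0(X,\Omega^q_X)=0$ for $q>0$. Moreover $H^2(X,\Z)=\Z c_1(L)$, $H^1(X,\Omega^1_X)=\C c_1(L)$ and $c_1c_2=24$.
\item $H^2(X,mL)=H^3(X,mL)=0$ for $m\geq0$, and
\[
h^0(X,L)\geq\chi(L)=\tfrac1{12}(r+1)(r+2)d+\tfrac2r+1 .
\]
In particular $\chi(L)=\frac d2+3\geq4$ if $r=1$, and $\chi(L)=d+2\geq3$ if $r=2$.
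\item Every $S\in|L|$ is integral, $H^1(S,\cO_S)=0$, and $H^0(X,L)\to H^0(S,L|_S)$ is surjective.
\item $H^2(X,T_X)=H^3(X,T_X)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
As $\Pic X$ is countable, $H^1(\cO_X)=0$. For $m\geq0$ the groups $H^2(mL)$ and $H^3(mL)$ are dual to $H^1(-(m+r)L)$ and $H^0(-(m+r)L)$. These vanish by Lemma~\ref{AN} and because $L$ is big. Now (1) and (2) follow from Hodge theory, the exponential sequence and Riemann--Roch.

The members of $|L|$ are integral since $L$ generates $\Pic X$. The rest of (3) follows from $H^1(\cO_X)=0$ and $H^2(-L)=H^1((1-r)L)^\vee=0$. Finally, $H^2(T_X)$ is dual to $H^1(\Omega^1_X(-rL))=0$, and $H^3(T_X)$ is dual to $H^0(\Omega^1_X(-rL))\subset H^0(\Omega_X^1)=0$.
\end{proof}

By (4), the Kuranishi space of $X$ is smooth. We always represent it by a ball so small that the Kodaira--Spencer map is surjective at each of its points.

\begin{lem}\label{family}
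Let $\fX\to B$ be a smooth family over a connected manifold. If one fibre satisfies Assumption~\ref{A}, then all fibres do, with the same $r$ and $d$. If moreover one fibre is Fano, then the Fano fibres are dense.
\end{lem}

\begin{proof}
Fix $m\geq1$. By Lemma~\ref{basic} and semicontinuity, $H^2(\fX_t,-mK_{\fX_t})=0$ for $t$ outside a proper analytic subset. So $h^0(-mK_{\fX_t})\geq\chi(-mK_{\fX_t})$ for these $t$, and then for all $t$ by semicontinuity. The right hand side grows like $r^3dm^3/6$. Thus every $-K_{\fX_t}$ is big and every fibre is Moishezon. By Ehresmann's theorem $b_1(\fX_t)=0$ and $H^2(\fX_t,\Z)\simeq\Z$. Hodge decomposition gives $\Pic\fX_t=H^2(\fX_t,\Z)$, and the first assertion follows.

Suppose that one fibre is Fano, and fix $m\gg0$. Remove successively the points $t$ where $-mK_{\fX_t}$ has higher cohomology, where it has base points, and where the induced morphism is not finite. At each step we remove a proper analytic subset of a connected manifold. The remaining fibres are Fano.
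\end{proof}

\begin{lem}\label{limit}
Let $X$ be a global deformation of Fano threefolds of Picard number~$1$. Then $X$ satisfies Assumption~\ref{A} and contains no integral curve of degree $0$. Every fibre of its Kuranishi family is again such a global deformation.
\end{lem}

\begin{proof}
By Lemma~\ref{family}, $X$ satisfies the assumption and has arbitrarily small Fano deformations. In particular its Kuranishi family has a Fano fibre. Curves of degree $0$ are excluded by Lemma~\ref{zero}.
\end{proof}

We now state the two main lemmas. They are proved in Section~\ref{proofs}.

\begin{lem}\label{general}
Let $X$ satisfy Assumption~\ref{A} and let $\fX\to B$ be its Kuranishi family. The negative curves in the fibres are smooth and rational, so they form an open subset $D$ of the Douady space of $\fX$. Moreover:
\begin{enumerate}
\item At each point $[C]$, the space $D$ is smooth of dimension $\dim B-K_{\fX}\cdot C$.
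\item For $[C]\in D$ outside a set of measure zero, $C$ is the only negative curve in its fibre $\fX_t$, and
\[
N^\vee_{C/\fX_t}\simeq\cO_C(a)\oplus\cO_C(b)\qquad\text{with}\quad 1\leq a\leq b\leq a+1 .
\]
\end{enumerate}
\end{lem}

\begin{lem}\label{nonegative}
A global deformation of Fano threefolds of Picard number $1$ contains no negative curve.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemmas~\ref{limit} and~\ref{nonegative}, the anticanonical bundle of any fibre is big and positive on every curve. It is ample by Lemma~\ref{bpf}. Picard number, index and degree are constant by Lemma~\ref{family}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{betti}]
We have seen that the Kuranishi space $B$ is smooth. The Douady space has countable topology \cite{Fjk}, so by Lemma~\ref{general}(1) the image of $D$ in $B$ has measure zero. Let $X'$ be a fibre outside this image. It satisfies Assumption~\ref{A}, and the big generator $L'$ of $\Pic X'$ is nef.

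By Lemma~\ref{bpf} there is a bimeromorphic morphism $\psi\colon X'\to\bar X$ onto a normal projective variety, with $L'=\psi^*\bar L$ for an ample line bundle $\bar L$. It contracts a finite number $n$ of integral curves, by Lemma~\ref{AN}. Hence $\bar X$ has terminal Gorenstein singularities, $-K_{\bar X}=r\bar L$, and $\Pic\bar X=\Z\bar L$.

Namikawa \cite{Nam} proved that a terminal Gorenstein Fano threefold is smoothable. Jahnke and Radloff \cite[Section~1]{JR} proved that the Picard group of the total space of such a smoothing restricts isomorphically to that of each fibre. So $\bar X$ deforms to a smooth Fano threefold $V$ of Picard number $1$, index $r$ and degree $d$.

We compare topological Euler numbers. Grauert--Riemenschneider vanishing gives $R^1\psi_*\cO_{X'}=0$. Thus the non-trivial fibres of $\psi$ are trees of smooth rational curves, and $e(X')=e(\bar X)+n$. The singularities of $\bar X$ are isolated hypersurface singularities, whose Milnor fibres are bouquets of $3$-spheres up to homotopy. Thus $e(V)\leq e(\bar X)$. Since $e=4-b_3$ for both $X'$ and $V$, we obtain
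\[
b_3(X)=b_3(X')\leq b_3(V)-n .
\]
If $b_3(X)=b_3(V)$, then $n=0$. So $X'$ is Fano, and so is $X$ by Theorem~\ref{main}. Conversely, if $X$ is Fano, it belongs to the same family as $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{homeo}]
Let $r$ and $d$ be the index and degree of $V$. Since $b_1(X)=0$ and $b_2(X)=1$, Hodge theory gives $\Pic X=H^2(X,\Z)\simeq\Z$. Together with $H^0(K_X)=0$ it also gives $\chi(\cO_X)=1$.

Let $h$ be the generator of $H^2(X,\Z)$ with $h^3=d$, and write $c_1(X)=xh$. Rational Pontryagin classes are topological invariants by Novikov's theorem. Hence $h\cdot p_1(X)=r^2d-48/r$, as on $V$. The identity $48=2c_1c_2=c_1(c_1^2-p_1)$ becomes
\[
(x-r)\bigl(dx(x+r)+48/r\bigr)=0 .
\]
The second factor is at least $(192-r^3d)/(4r)$, which is positive because $r^3d\leq64$. So $x=r$ and $K_X^3<0$.

One of $\pm h$ is big, as $X$ is Moishezon. If $-h$ were big, then $K_X$ would be nef by Lemma~\ref{zero}, contradicting $K_X^3<0$. So $h$ is big, and the equality case of Theorem~\ref{betti} applies.
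\end{proof}

\section{An example}

Negative curves do occur under Assumption~\ref{A}. Examples of index $2$ are given in \cite[5.3.14]{Kol91} and \cite[Section~4]{Dor}. The following one has index $1$. It is not used in the proofs, but it explains why a separate argument is needed in Section~\ref{solid}.

\begin{prop}
There is a threefold $X$ satisfying Assumption~\ref{A}, with $r=1$, $d=2$ and $b_3(X)=76$, which contains a curve $C$ with $K_X\cdot C=1$.
\end{prop}

\begin{proof}
Let $f_3,f_5$ be general forms of degrees $3,5$ in $x_0,\dots,x_3$. The hypersurface
\[
x_0y^2+2f_3y-f_5=0\qquad\text{in }\PP(1,1,1,1,2)
\]
is quasi-smooth, and its class group is freely generated by $\cO(1)=-K$. Blowing up its singular point gives a smooth threefold $Y_1$, with exceptional divisor $E_1\simeq\PP^2$ of normal bundle $\cO(-2)$. The anticanonical model of $Y_1$ is the double solid $w^2=f_3^2+x_0f_5$. It has $15$ nodes, and $Y_1$ is a small resolution of it. Each of the $15$ exceptional curves meets $E_1$ transversally in one point.

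Flop exactly one of them, obtaining a threefold $Y$. The transform of $E_1$ is a surface $E\simeq\FF_1$, whose $(-1)$-curve $\sigma$ is the flopped curve. We have $E|_E=-2h+\sigma$, where $h$ is the class of a line. This has degree $-1$ on the rulings. By the theorem of Fujiki and Nakano, $Y$ is the blow-up of a threefold $X$ along a smooth rational curve $C$, with exceptional divisor $E$.

The threefold $X$ is isomorphic in codimension one to the hypersurface, so $-K_X$ is big and generates $\Pic X$. Moreover $K_X\cdot C=(K_Y-E)\cdot\sigma=1$, and hence $(-K_X)^3=(-K_Y)^3=2$. A smooth sextic double solid has Euler number $-100$. Thus $e(Y)=-100+2\cdot15$ and $e(X)=-72$.
\end{proof}

\section{Proofs of the main lemmas}\label{proofs}

Throughout this section $X$ satisfies Assumption~\ref{A} with $r\leq2$.

\subsection{Curves in the base locus}

The next lemma plays the role that Nakamura's lemma on subcurves \cite[Lemma~3.2]{Nak96} has in index $2$.

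\begin{lem}\label{tree}
Let $Z\subset X$ be a closed subspace of dimension $1$. Let $W\subset H^0(X,\cI_Z\otimes L)$ be a subspace of dimension at least $2$. Assume that either
\begin{enumerate}
\item $W=H^0(X,L)$, or
\item $Z$ is reduced and $W=H^0(X,\cI_C^2\otimes L)$ for a smooth component $C$ of $Z$.
\end{enumerate}
Then $H^1(Z,\cO_Z)=0$.
\end{lem}

\begin{proof}
Let $S$ be the divisor of a non-zero element of $W$, and let $\cJ\subset\cO_S$ be the ideal of $Z$. Since $H^1(\cO_S)=0$, Serre duality on $S$ gives an exact sequence
\begin{equation}\label{dual}
0\to H^0(S,\omega_S)\to\Hom(\cJ,\omega_S)\to H^1(Z,\cO_Z)^\vee\to0 .
\end{equation}

We claim that $\Hom(\cJ,\cO_S)=\C$. An element $\theta$ of this space is a meromorphic function on $S$. Multiplication by $\theta$ maps $W|_S$ into $H^0(S,L|_S)=H^0(X,L)|_S$. It suffices to show that it maps $W|_S$ into itself. Indeed, it then has an eigenvector in the non-zero space $W|_S$, and so $\theta$ is constant because $S$ is integral.

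In case (1) there is nothing to show. In case (2), $\cJ$ is the ideal of $C$ near a general point of $C$, and there $\theta\cJ\subset\cJ$. For otherwise $\theta\cJ=\cO_S$ at a general point of $C$. The smooth curve $C$ would be a Cartier divisor on $S$ at that point, although $S$ is singular along $C$. It follows that $\theta\cJ^2\subset\cJ^2$ generically along $C$. Since $\cI_S\subset\cI_C^2$, any lift to $X$ of an element of $\theta W|_S$ vanishes to order two along $C$, so it lies in $W$. This proves the claim.

If $r=1$, then $\omega_S=\cO_S$ and \eqref{dual} gives the assertion. If $r=2$, then $\omega_S=-L|_S$ and $h^0(L|_S)\geq2$. So the claim forces $\Hom(\cJ,\omega_S)=0$, and we conclude again by \eqref{dual}.
\end{proof}

A negative curve $C$ lies in $\Bs|L|$. By the lemma it is smooth and rational, which is the first assertion of Lemma~\ref{general}. Adjunction gives
\begin{equation}\label{adj}
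\deg N^\vee_{C/X}=K_X\cdot C+2,\qquad\chi(N_{C/X})=-K_X\cdot C .
\end{equation}

\begin{lem}\label{count}
Let $Z\subset X$ be a closed subspace of dimension $1$ on which all sections of $L$ vanish. Then $H^2(X,\cI_Z\otimes L)=0$, and hence
\[
h^0(X,L)\geq\chi(L)-\chi(L|_Z).
\]
\end{lem}

\begin{proof}
Take $S\in|L|$ and let $\cJ\subset\cO_S$ be the ideal of $Z$. Since $H^2(\cO_X)=0$, the group $H^2(\cI_Z\otimes L)$ injects into $H^2(S,\cJ\otimes L)=\Hom(\cJ\otimes L,\omega_S)^\vee$. A non-zero homomorphism $\cJ\otimes L\to\omega_S$ would be injective. But $h^0(\cJ\otimes L)\geq2$ and $h^0(\omega_S)\leq1$. This proves the vanishing, and it follows that $h^0(L)=h^0(\cI_Z\otimes L)\geq\chi(\cI_Z\otimes L)$.
\end{proof}

\subsection{A vanishing theorem}

\begin{prop}\label{vanishing}
We have $H^2(X,T_X\otimes\cI_Z)=0$ in each of the following cases.
\begin{itemize}
\item[(a)] $Z$ is the reduced union of one or two negative curves.
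\item[(b)] $C$ is a negative curve with $N^\vee_{C/X}=\cO_C(a)\oplus\cO_C(b)$ and $1\leq a\leq b-2$, and $\cI_Z$ is the kernel of the projection $\cI_C\to\cO_C(a)$.
\end{itemize}
\end{prop}

\begin{proof}
In case (b) we have $K_X\cdot C=a+b-2\geq2a$. So $L\otimes\cO_C(a)$ has negative degree if $r=1$, and non-positive degree if $r=2$. In both cases (a) and (b) we therefore have $H^0(\cI_Z\otimes L)=H^0(L)$ if $r=1$, and $h^0(\cI_Z\otimes L)\geq h^0(L)-1\geq2$ if $r=2$.

By Serre duality we must show that every extension
\begin{equation}\label{ext}
0\to\Omega^1_X((1-r)L)\to\cF\to\cI_Z\otimes L\to0
\end{equation}
splits. It is enough to split it outside a subset of codimension two, since a retraction onto the locally free subsheaf extends by Hartogs' theorem. Note that $\cF$ is torsion free, and that two independent sections of $L$ have no common zeros in codimension one.

Let $r=2$. Choose independent sections $v,w$ of $\cI_Z\otimes L$. By Lemma~\ref{AN} they lift to sections $\tilde v,\tilde w$ of $\cF$. Then $v\tilde w-w\tilde v\in H^0(\Omega^1_X)=0$. So $\tilde v/v=\tilde w/w$ splits \eqref{ext} outside $\{v=w=0\}$.

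From now on let $r=1$, and suppose that \eqref{ext} does not split. Consider the connecting map
\[
\delta\colon H^0(X,L)\to H^1(X,\Omega_X^1)=\C c_1(L).
\]
Its kernel is $H^0(\cF)$, of dimension at least $h^0(L)-1\geq3$. Let $\cG\subset\cF$ be the subsheaf generated by global sections. Let $n$ be its rank and write $\det\cG=cL$, where $c\geq0$.

The map $\cG\to L$ is surjective in codimension one. If $n=1$, it would split \eqref{ext}; so $n\geq2$. Its kernel is a subsheaf of $\Omega_X^1$ of rank $n-1$ and determinant $(c-1)L$. As $H^0(\Omega_X^{n-1})=0$, we get $c=0$. Hence $n$ general sections define a map $\cO_X^{\oplus n}\to\cG$ which is an isomorphism in codimension one, and therefore an isomorphism. Thus
\[
n=h^0(\cF)\in\{3,4\},\qquad h^0(L)\leq n+1 .
\]
By Lemma~\ref{count}, every negative curve $C$ satisfies
\begin{equation}\label{small}
n+1\geq h^0(L)\geq\tfrac d2+2+K_X\cdot C .
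\end{equation}

\smallskip\noindent\textsc{First case: $n=4$.}
Since $\det\cF$ is trivial, the inclusion $\cO_X^{\oplus4}\subset\cF$ is an equality. Therefore
\[
0=L\cdot c_2(\cF)=L\cdot\bigl(c_2(X)-L^2+[Z]\bigr)=24-d+L\cdot[Z].
\]
By \eqref{small} we have $d\leq4$, and $L\cdot C\geq-2$ for every negative curve $C$. So $L\cdot[Z]\geq-4$, a contradiction.

\smallskip\noindent\textsc{Second case: $n=3$.}
Now $h^0(L)=\chi(L)=4$ and $\delta\neq0$. By \eqref{small} every negative curve has $K_X\cdot C=1$, which rules out (b). If $Z=C\cup C'$, then Lemma~\ref{count} gives $0\leq\chi(L|_Z)=-\operatorname{length}(C\cap C')$. So $Z$ is a disjoint union of smooth rational curves.

Choose $s\in H^0(L)$ with $\delta(s)\neq0$, and let $S$ be its divisor. Let $\mu\colon\tilde S\to S\subset X$ be a resolution such that $\Delta=\mu^{-1}(Z)_{\mathrm{red}}$ is a simple normal crossing divisor. The smooth Moishezon surface $\tilde S$ is projective. We claim that
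\begin{equation}\label{logzero}
\mu^*\delta(s)\ \text{ maps to zero in }\ H^1(\tilde S,\Omega^1_{\tilde S}(\log\Delta)).
\end{equation}

The class $\delta(s)$ is represented by the differences of local lifts $\tilde s$ of $s$ to $\cF$. On $S\setminus Z$ such a lift restricts to a section $\gamma$ of $\Omega^1_X|_S$. It suffices to show that the forms $\mu^*\gamma$ have logarithmic poles along $\Delta$. This does not depend on the choice of the lift.

Near a point of a component $C$ of $Z$, choose a generator $e$ of $L$ and generators $x,y$ of $\cI_C$, neither of which vanishes on a branch of $S$. Lift $xe,ye$ to sections $\tilde x,\tilde y$ of $\cF$. Then $\eta=y\tilde x-x\tilde y$ is a holomorphic $1$-form. The rule $(x\wedge y)\otimes e\mapsto\eta|_C$ is independent of all choices, and it defines a global homomorphism
\[
\det N^\vee_{C/X}\otimes L|_C\to\Omega^1_X|_C .
\]
The source has degree $2$ by \eqref{adj}, so the composition with $\Omega_X^1|_C\to\Omega^1_C$ vanishes. Thus we can write
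\[
\eta=\alpha\,dx+\beta\,dy+x\eta_1+y\eta_2
\]
with holomorphic functions $\alpha,\beta$ and holomorphic forms $\eta_1,\eta_2$. Write $s=(ux+vy)e$ and take $\tilde s=u\tilde x+v\tilde y$. On $S$ we have $ux+vy=0$, hence $y\gamma=u\eta$ and
\[
\gamma=-v\alpha\,\frac{dx}{x}+u\beta\,\frac{dy}{y}-v\eta_1+u\eta_2 .
\]
So $\mu^*\gamma$, which is holomorphic outside $\Delta$, has logarithmic poles. This proves \eqref{logzero}.

By the residue sequence, $c_1(\mu^*L)$ lies in the complex span of the components of $\Delta$, hence in their rational span. Write $\mu^*L\equiv\Delta_+-\Delta_-$, where $\Delta_\pm$ are effective $\Q$-divisors supported on $\Delta$ without common components. Since $(\mu^*L)^2=d>0$, one of $\Delta_\pm$ has positive square and is therefore big. The moving part of a large multiple gives a non-zero effective divisor $P$ supported on $\Delta$ such that $|P|$ has no fixed component.

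Since $\Delta$ lies over negative curves, $\mu^*L\cdot P\leq0$. On the other hand, by Lemma~\ref{AN}(1), $\mu^*L$ is positive on every component of a general member of $|P|$. This contradiction completes the proof.
\end{proof}

\subsection{Negative curves in general position}

\begin{proof}[Proof of Lemma~\ref{general}]
All fibres satisfy Assumption~\ref{A} by Lemma~\ref{family}. Let $p\colon D\to B$ be the natural map. Let $C\subset\fX_t$ be a negative curve, and put $N_C=N_{C/\fX_t}$. The connecting map of
\[
0\to N_C\to N_{C/\fX}\to T_tB\otimes\cO_C\to0
\]
is the composition
\[
T_tB\to H^1(\fX_t,T_{\fX_t})\to H^1(C,T_{\fX_t}|_C)\to H^1(C,N_C).
\]
All three maps are surjective, the second by Proposition~\ref{vanishing}. Hence $H^1(N_{C/\fX})=0$, and (1) follows from \eqref{adj}. We also see that the differential of $p$ at $[C]$ has kernel $H^0(N_C)$ and cokernel $H^1(N_C)$.

Let $C'\neq C$ be a second negative curve in $\fX_t$. The map $T_{\fX_t}|_{C\cup C'}\to N_C\oplus N_{C'}$ is generically surjective, hence surjective on $H^1$. So Proposition~\ref{vanishing} shows that
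\[
T_tB\to H^1(N_C)\oplus H^1(N_{C'})
\]
is surjective. This means that the germs of $p$ at $[C]$ and at $[C']$ are transversal. Therefore $D\times_BD$ is smooth at $([C],[C'])$, of dimension
\[
\dim_{[C]}D-K_{\fX}\cdot C'<\dim_{[C]}D .
\]
As $D$ has countable topology \cite{Fjk}, the complement of the diagonal in $D\times_BD$ projects to a set of measure zero in $D$. Outside this set, $C$ is the only negative curve in its fibre.

The fibres of $p$ are finite. So, outside a further set of measure zero, $p$ is an immersion and the splitting type of $N_C$ is locally constant. At such a point write $N_C^\vee=\cO_C(a)\oplus\cO_C(b)$ with $a\leq b$. Then $a\geq1$, because $H^0(N_C)=0$.

Suppose that $b\geq a+2$. By Proposition~\ref{vanishing}(b) the composition
\[
H^1(T_{\fX_t}\otimes\cI_C)\to H^1(N_C\otimes N_C^\vee)\to H^1(N_C\otimes\cO_C(a))
\]
is surjective, and its target contains $H^1(\cO_C(a-b))\neq0$. A class in the first group defines a first order deformation of the pair $(\fX_t,C)$. Its image in the second group is the induced deformation of the normal bundle. So there is a first order deformation of the pair which deforms $N_C$ non-trivially. It comes from a tangent vector of $D$, because the Kodaira--Spencer map is surjective. But $D$ is smooth and the splitting type is constant near $[C]$, so the family of normal bundles is locally trivial there. This is a contradiction.
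\end{proof}

\subsection{A minimal negative curve}

The rest of the paper proves Lemma~\ref{nonegative}. Suppose that it is false. Among all negative curves $C$ on all global deformations $X$ of Fano threefolds of Picard number $1$, choose one for which
\[
k=K_X\cdot C\geq1
\]
is minimal. By Lemmas~\ref{limit} and~\ref{general} we may deform the pair $(X,C)$ and assume that
\begin{equation}\label{setup}
\begin{gathered}
L\cdot Q\geq1\quad\text{for every integral curve }Q\neq C,\\
N^\vee_{C/X}=\cO_C(a)\oplus\cO_C(b),\qquad1\leq a\leq b\leq a+1,\qquad a+b=k+2 .
\end{gathered}
\end{equation}
Let $\fX\to B$ be the Kuranishi family of this $X$. Since $H^0(N_{C/X})=0$, a small neighbourhood of $[C]$ in $D$ maps isomorphically onto a submanifold $B_C\subset B$ of codimension $k$.

The minimality of $k$ is used through the following lemma.

\begin{lem}\label{glue}
Let $Q\neq C$ be a smooth rational curve in $X$ such that $C\cap Q$ is a single reduced point. Assume that $m=-K_X\cdot Q\leq k$. Then $Q$ moves in a family of dimension at least $m$ of distinct smooth rational curves in $X$, each meeting $C$ in a single reduced point.
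\end{lem}

\begin{proof}
The curve $\Gamma=C\cup Q$ is nodal of arithmetic genus $0$. The Douady space of $\fX$ therefore has dimension at least
\[
\chi(N_{\Gamma/\fX})=\dim B+m-k
\]
at $[\Gamma]$. Every nearby curve lies in a fibre. It is either smooth, or the union of small deformations of $C$ and $Q$ meeting in one node.

A smooth one would be an integral curve of canonical degree $k-m$, where $0\leq k-m<k$. This is impossible by Lemma~\ref{limit} and the minimality of $k$. So the germ of the Douady space at $[\Gamma]$ maps into $B_C$, and its fibre over $0$ has dimension at least $m$. This fibre consists of curves $C\cup Q'$ with $Q'$ as required.
\end{proof}

Let $f\colon Y\to X$ be the blow-up along $C$, with exceptional divisor $E$, and put
\[
M=-K_Y-E=rf^*L-2E .
\]
By \eqref{setup}, $E$ is $\FF_0$ or $\FF_1$, and both $-E|_E$ and $M|_E=-K_E$ are ample. From $E^3=k+2$ and $rf^*L\cdot E^2=k$ we get
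\begin{equation}\label{numbers}
M^2\cdot E=8,\qquad M\cdot E^2=-k-4 .
\end{equation}
We distinguish two cases, according to whether $|M|$ is known to contain a pencil.

\subsection{The pencil case}

Assume that $r=2$, or that $r=1$ and $h^0(X,\cI_C^2\otimes L)\geq2$.

\begin{lem}\label{projective}
The line bundle $M$ is nef and $Y$ is projective.
\end{lem}

\begin{proof}
Suppose that $M\cdot\tilde Q<0$ for an integral curve $\tilde Q\subset Y$. Then $\tilde Q\not\subset E$, so $Q=f(\tilde Q)$ is a curve with $L\cdot Q\geq1$. Put $W=H^0(L)$ if $r=2$, and $W=H^0(\cI_C^2\otimes L)$ if $r=1$. The elements of $W$ are the sections of $f^*L-E=\frac12M$ or of $M$, respectively. So they all vanish on $C\cup Q$.

By Lemma~\ref{tree}, $H^1(\cO_{C\cup Q})=0$. Hence $Q$ is smooth and rational, and $E\cdot\tilde Q=\operatorname{length}(C\cap Q)\leq1$. Now $M\cdot\tilde Q<0$ forces
\[
r=1,\qquad L\cdot Q=1,\qquad E\cdot\tilde Q=1 .
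\]
By Lemma~\ref{glue} there are infinitely many curves with these intersection numbers. They all lie in the base locus of $W$, which has dimension at most $1$. This is absurd, so $M$ is nef.

For a small rational $\varepsilon>0$ consider
\[
M-\varepsilon f^*K_X=-(1+\varepsilon)\Bigl(K_Y+\frac{1-\varepsilon}{1+\varepsilon}E\Bigr).
\]
This class is big. It is ample on $E$, and by \eqref{setup} it is positive on every integral curve not contained in $E$. By Lemma~\ref{bpf} it is ample.
\end{proof}

The Picard number of $Y$ is $2$. Choose an extremal ray $R$ of its cone of curves with $E\cdot R>0$. Then $-K_Y\cdot R=(M+E)\cdot R>0$. Let $\varphi\colon Y\to Y'$ be the contraction of $R$. Since $-E|_E$ is ample, $\varphi|_E$ is finite, and so $\dim Y'\geq2$. Moreover $\varphi$ contracts no divisor to a point, as such a divisor would meet $E$ in a curve.

By Mori's classification \cite{Mor}, $Y'$ is smooth, and $\varphi$ is either the blow-up of a smooth curve or a conic bundle. We claim that in both cases $k\geq2$ and $\varphi$ contracts a smooth rational curve $\ell$ with $-K_Y\cdot\ell=1$. Note that such a curve satisfies
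\begin{equation}\label{line}
E\cdot\ell=1,\qquad M\cdot\ell=0 ,
\end{equation}
because $E\cdot\ell>0$ and $M$ is nef.

Suppose that $\varphi$ is a blow-up. Take for $\ell$ a non-trivial fibre. By \eqref{line}, $M=\varphi^*M'$ for a line bundle $M'$ on $Y'$, and $-K_{Y'}=M'+\varphi_*E$. So $Y'$ is a Fano threefold of Picard number $1$ and of index $r'\geq2$. If $k=1$, then $r=1$ and $M=f^*L-2E$ is primitive. Hence $M'$ is the ample generator, and
\[
8=M^2\cdot E=(r'-1)M'^3 .
\]
But the right hand side is $3$ if $r'=4$, is $4$ if $r'=3$, and is at most $5$ if $r'=2$ \cite{IP}. Thus $k\geq2$.

Suppose that $\varphi$ is a conic bundle. Then $Y'=\PP^2$, as it has Picard number $1$ and is dominated by $E$. The finite map $E\to\PP^2$ is not an isomorphism, so its degree is at least $2$. Since $M+E$ has degree $2$ on the fibres, this degree is exactly $2$ and $M\cdot R=0$. By \eqref{numbers}, $M=\varphi^*\cO(2)$. So $rf^*L=M+2E$ is divisible by $2$, whence $r=2$ and $k\geq2$. The discriminant curve of $\varphi$ has degree (see \cite[Chapter~7]{IP})
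\[
12-K_Y^2\cdot\varphi^*\cO(1)=12-\tfrac12(M+E)^2\cdot M=6+\tfrac k2>0 .
\]
So there is a singular fibre, and we take for $\ell$ one of its reduced components. The claim is proved.

By \eqref{line}, $Q=f(\ell)$ is a smooth rational curve meeting $C$ in a single reduced point, and $-K_X\cdot Q=2\leq k$. Lemma~\ref{glue} yields a two-dimensional family of curves in $Y$ numerically equivalent to $\ell$. They are components of non-trivial fibres of the blow-up, or of singular fibres of the conic bundle. But those form a family of dimension $1$. This contradiction excludes the pencil case.

\subsection{The double solid case}\label{solid}

It remains to assume that $r=1$ and $h^0(\cI_C^2\otimes L)\leq1$. The space $H^0(\cI_C^2\otimes L)$ is the kernel of
\begin{equation}\label{restr}
H^0(X,L)\to H^0(C,N^\vee_{C/X}\otimes L).
\end{equation}
The source has dimension at least $\frac d2+3\geq4$. By \eqref{setup} the target has dimension $\max(4-k,0)$. Hence
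\[
k=1,\qquad d=2,\qquad h^0(L)=4,
\]
and \eqref{restr} is surjective. The nearby Fano threefolds are sextic double solids, so $c_3(X)=-100$. Riemann--Roch gives $\chi(T_X)=\frac12c_1^3-\frac{19}{24}c_1c_2+\frac12c_3=-68$. By Lemma~\ref{basic}(4),
\begin{equation}\label{moduli}
h^1(T_{\fX_t})=68+h^0(T_{\fX_t})\quad\text{for all }t\in B,\qquad\dim B_C=67+h^0(T_X).
\end{equation}
We show that the pair $(X,C)$ cannot have so many moduli.

Put $A=-K_Y=f^*L-E$. Then $A^3=2$ and $h^0(A)=4$.

\begin{lem}\label{double}
The system $|A|$ defines a morphism $Y\to\PP^3$ of degree $2$, which maps $E$ birationally onto a plane. Moreover $H^q(Y,A)=0$ for $q>0$.
\end{lem}

\begin{proof}
We have $N^\vee_{C/X}\otimes L=\cO_C\oplus\cO_C(1)$, and \eqref{restr} is surjective. So $|A|$ has no base point on $E$, and it induces the blow-down of $E=\FF_1$ to a plane. The closure of the image of $Y$ is irreducible, contains this plane, and spans $\PP^3$. Hence it is $\PP^3$. The base locus of $|A|$ contains no divisor. Any curve in it is disjoint from $E$, and so has positive $A$-degree by \eqref{setup}.

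Let $\Gamma$ be the intersection of two general members of $|A|$. Then $A\cdot\Gamma=2$ and $\omega_\Gamma=A|_\Gamma$. By Bertini's theorem $\Gamma\setminus\Bs|A|$ is smooth and irreducible. Its closure $\Gamma_0$ dominates a line in $\PP^3$. Therefore $A\cdot\Gamma_0\geq1$, and the inequality is strict if $\Gamma_0$ meets $\Bs|A|$.

Suppose that $\Bs|A|$ contains an integral curve $\Gamma_1$. Comparing degrees, we find that $\Gamma$ is the disjoint union of $\Gamma_0$ and $\Gamma_1$, both of multiplicity one and of degree one. Then $\omega_{\Gamma_1}=A|_{\Gamma_1}$ has odd degree, which is impossible.

So $\Gamma$ is an integral Gorenstein curve of arithmetic genus $2$. The restriction of $H^0(A)$ to $\Gamma$ has dimension $2$, hence equals $H^0(\omega_\Gamma)$. The dualizing sheaf of an integral Gorenstein curve of positive arithmetic genus is globally generated \cite[Theorem~1.6]{Har}. Since $\Bs|A|\subset\Gamma$, the system $|A|$ is free. The morphism has degree $A^3=2$.

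Finally $H^q(Y,A)=H^q(X,\cI_C\otimes L)$. This vanishes for $q=2,3$ by Lemmas~\ref{count} and~\ref{basic}. It then vanishes for $q=1$, because $\chi(\cI_C\otimes L)=4=h^0(\cI_C\otimes L)$.
\end{proof}

Let $\fY\to B_C$ be the family obtained by blowing up the deformations of $C$, with exceptional divisors $E_t\subset\fY_t$. By Lemma~\ref{double}, after shrinking $B_C$ the sections of $A$ extend and define a morphism $\fY\to\PP^3\times B_C$ of degree $2$. We choose them so that every $E_t$ is blown down to the plane $x_0=0$.

The Stein factorization $\bar\fY$ is a normal double cover of $\PP^3\times B_C$. It is thus given by an equation
\[
w^2=F_t(x_0,\dots,x_3),
\]
where the form $F_t$ depends holomorphically on $t$ and is square-free for general $t$. Since $K_{\fY}$ is the pull-back of $\cO(-1)$, the $F_t$ are sextics and $\fY\to\bar\fY$ is crepant. The pull-back of $w$ to $E_t$ comes from a cubic form on the plane. Hence $F_t$ has the shape
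\[
F_t=x_0f_5(x_0,\dots,x_3)+f_3(x_1,x_2,x_3)^2 .
\]
Such sextics depend on at most $56+10=66$ parameters. By \eqref{moduli}, through a general point $t\in B_C$ there passes a germ of a submanifold $\Lambda\subset B_C$ on which the sextic is constant, with
\begin{equation}\label{toobig}
\dim\Lambda\geq1+h^0(T_X).
\end{equation}

Both $\fY|_\Lambda$ and $\fY_t\times\Lambda$ are crepant resolutions of $\bar\fY_t\times\Lambda$. On a common resolution their relative canonical divisors coincide, so the same divisors are exceptional over both. Thus they are isomorphic in codimension one, over $\Lambda$.

Consequently every vector field on $\Lambda$ lifts to $\fY|_\Lambda$, and hence to $\fX|_\Lambda$, outside an analytic subset of codimension two. By Hartogs' theorem the lift is holomorphic on all of $\fX|_\Lambda$. So $T_t\Lambda$ lies in the kernel of the surjective Kodaira--Spencer map $T_tB\to H^1(T_{\fX_t})$. By \eqref{moduli} this kernel has dimension
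\[
h^0(T_X)-h^0(T_{\fX_t})\leq h^0(T_X),
\]
which contradicts \eqref{toobig}. This proves Lemma~\ref{nonegative}, and with it Theorems~\ref{main}, \ref{homeo} and~\ref{betti}. \qed

\end{document}
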